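# Nilpotent Kähler groups of every nilpotency class

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 2$ we construct a smooth complex projective surface whose fundamental group is torsion-free nilpotent of class exactly $n$. This answers a question raised by Campana in 1995. As a consequence, every finitely generated nilpotent group is a subgroup of a nilpotent Kähler group.

## 1. Introduction

Chen [Ch] attached to a manifold a flat connection whose fibre is the Malcev Lie algebra of the fundamental group. Sibilia [Si] constructs equivariant and holomorphic versions of this connection from $1$-minimal models. These constructions compute the Lie algebra from a model, but they do not say which Lie algebras occur for algebraic varieties. The most basic case is that of a torsion-free nilpotent fundamental group. Then the connection has finitely many terms and faithful monodromy, and the first question is how large the nilpotency class can be.

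### Previous results

A *Kähler group* is the fundamental group of a compact Kähler manifold. Torsion-free nilpotent Kähler groups of class two are known from the work of Sommese and Van de Ven [SV], Campana [Ca], and Carlson and Toledo [CT]. Campana asked whether higher class is possible [Ca, Remarque 1.5]. Aguilar Aguilar and Campana [AC, Question 25] state the problem as follows: can a torsion-free nilpotent Kähler group have class at least three, and can its class be arbitrarily large?

A negative answer had been conjectured; see [R1]. Up to finite index, the bound two holds for varieties with a dominant higher Albanese map of level at least three [R1], for aspherical varieties with virtually nilpotent fundamental group [R2], and for special varieties [CDHP, JL].

For non-compact varieties the bound fails. In November 2026, Polevoy and Rogov [PR] constructed an affine surface whose fundamental group is metabelian and virtually nilpotent of class three. They report that Shimoji has quasi-projective examples of higher class, and they record that the compact Kähler problem remains open.

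### New results

Let $\mathrm{UT}_{n+1}$ be the group of upper unitriangular $(n+1)\times(n+1)$ matrices.

**Theorem A.** *For every $n\ge2$ there is a smooth complex projective surface $Z_n$ such that $\pi_1(Z_n)$ is torsion-free nilpotent of class exactly $n$. Moreover $b_1(Z_n)=n2^n$, and $\pi_1(Z_n)$ contains a subgroup isomorphic to $\mathrm{UT}_{n+1}(\mathbb Z)$.*

**Corollary B.** *Every finitely generated nilpotent group embeds in a nilpotent group which is the fundamental group of a smooth complex projective surface.*

Thus both parts of the question have a positive answer, and even the derived length of torsion-free nilpotent Kähler groups is unbounded. One cannot replace containment by equality in Theorem A: for $n\geq 3$ the group $\mathrm{UT}_{n+1}(\mathbb Z)$ is not even quasi-projective [Sh].

### Outline

We start from the space $X$ of configurations consisting of $n$ lines and a quadratic form, with all Gram determinants nonzero. Its boundary divisors are indexed by the subsets of $\{1,\dots,n\}$.

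In §3 we show that $\pi_1(X)$ becomes solvable when the fourth powers of the meridians are killed. The reason is that incomparable subsets give commuting normal subgroups.

In §4 we cut $X$ down to a surface and compactify a finite cover of it. By Delzant's theorem, the resulting projective surface has virtually nilpotent fundamental group. The last cut is subject to an interpolation condition.

In §5 we map this surface to an elliptic curve once for each edge of the $n$-cube, and prove a cup-product relation for each square of the cube. This is where the interpolation condition is used. In §6 we deduce that the class is $n$.

The pattern of relations is suggested by Schläfli's differential formula for simplices and Aomoto's work on it [Ao]. The commutation argument is in the spirit of the Oka–Sakamoto product theorem [OS]. No result of either paper is used.

## 2. Quoted results

All varieties are complex and quasi-projective, and $i=\sqrt{-1}$.

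A *meridian* of a component of a hypersurface $D$ in a smooth connected variety $M$ is a loop, joined to the base point, around a small disc transversal to that component at a smooth point of $D$. All meridians of one component are conjugate. The map $\pi_1(M\setminus D)\to\pi_1(M)$ is onto, and its kernel is generated by the meridians.

**(L) The Lefschetz theorem** [GM, Part II, §1.1]. Let $M$ be a smooth connected variety and $f:M\to\mathbb P^N$ a morphism, not necessarily proper, whose nonempty fibres all have dimension $k$. Let $H$ be a general linear subspace of codimension at most $\dim M-k-2$. Then $f^{-1}(H)$ is connected and $\pi_1(f^{-1}(H))\to\pi_1(M)$ is an isomorphism.

**(D) Delzant's theorem** [De]. A solvable Kähler group is virtually nilpotent.

**(F) Formality** [DGMS; Su; ABCKT, Chapter 3]. Let $Z$ be a compact Kähler manifold. Let $\mathfrak h(Z)$ be the graded Lie algebra generated by $H_1(Z,\mathbb Q)$, with relations the image of the dual of the cup product. Then the natural map $\mathfrak h(Z)\to \operatorname{gr}\pi_1(Z)\otimes\mathbb Q$ is an isomorphism, where $\operatorname{gr}$ refers to the lower central series. The rational Malcev Lie algebra of $\pi_1(Z)$ is isomorphic to the degree completion of $\mathfrak h(Z)$.

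Explicitly, let $(\theta_\sigma)$ be a basis of $H^1(Z,\mathbb C)$ with dual basis $(x_\sigma)$. The relations of $\mathfrak h(Z)\otimes\mathbb C$ are obtained by applying linear forms on $H^2(Z,\mathbb C)$ to
$$
\sum_{\{\sigma,\sigma'\}}\theta_\sigma\theta_{\sigma'}\otimes[x_\sigma,x_{\sigma'}]=0. \tag{1}
$$

## 3. A solvable group

Fix $n\ge2$. The letters $A,B,C,S,T,V$ denote subsets of $[n]=\{1,\dots,n\}$. We write $A\lessdot B$ if $A\subset B$ and $|B|=|A|+1$. Put $U=\mathbb C^n$, and let $Q$ be the vector space of symmetric bilinear forms on $U\oplus\mathbb Ce$.

Independent lines $L_1,\dots,L_n\subset U$ determine subspaces $L_S=\bigoplus_{k\in S}L_k$. Let $\overline\Sigma$ be the closure of the set of these tuples $(L_S)$ in $\prod_S\mathrm{Gr}(|S|,U)$. The inclusions $L_S\subset L_T$ for $S\subset T$ persist on $\overline\Sigma$.

For $j\ne k$, let $\Sigma_{jk}\subset\overline\Sigma$ be the open set on which the plane $P=L_{\{j,k\}}$ and the lines $L_l$ with $l\neq j,k$ span $U$. A point of $\Sigma_{jk}$ is the same as a decomposition $U=P\oplus\bigoplus_{l\ne j,k}L_l$ together with two lines $L_j,L_k\subset P$, **which may coincide**. Indeed, these data determine every $L_S$, and each choice is a limit of choices with $L_j\ne L_k$. In particular $\Sigma_{jk}$ is smooth.

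Choose a projective resolution $\Sigma\to\overline\Sigma$ which is an isomorphism over the smooth locus. Then $\Sigma$ contains every $\Sigma_{jk}$ and carries subbundles $L_S\subset U\otimes\mathcal O$. It is rational, hence simply connected.

On $\Sigma\times Q$ consider the sections of line bundles
$$
\Delta_S=\det(q|_{L_S}),\qquad \Delta'_S=\det(q|_{L_S\oplus\mathbb Ce}),
$$
with zero divisors $D_S$ and $D'_S$. Here $\Delta_\emptyset=1$. The other divisors are reduced, irreducible and pairwise distinct, because this is true of the principal minors of a generic symmetric matrix. Define
$$
X=(\Sigma\times Q)\setminus\bigcup_S(D_S\cup D'_S),\qquad
\widehat G=\pi_1(X)/\langle\text{fourth powers of meridians}\rangle .
$$
Let $N_S\subset\widehat G$ be the normal subgroup generated by the meridians of $D_S$ and $D'_S$.

**Lemma 3.1.** *If $S$ and $T$ are incomparable, then $[N_S,N_T]=1$.*

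*Proof.* Choose $j\in S\setminus T$ and $k\in T\setminus S$. Let $\mathcal B$ be the variety of tuples $(P,(L_l)_{l\ne j,k},q)$, and let $\mathcal P\to\mathcal B$ be the $\mathbb P^1$-bundle of lines in $P$. Then
$$\Sigma_{jk}\times Q=\mathcal P\times_{\mathcal B}\mathcal P,$$
where the two factors record $L_j$ and $L_k$.

If $A$ contains both or neither of $j,k$, then $D_A$ and $D'_A$ are pulled back from $\mathcal B$. If $A$ contains exactly one of them, these divisors are pulled back from the corresponding factor $\mathcal P$. In that case they dominate $\mathcal B$, since on a general fibre $\mathbb P^1$ each is the zero set of a nonzero quadratic form.

Choose a dense open set $\mathcal B^\circ$ which avoids the divisors of the first kind, and over which the union of the divisors in each factor is finite étale. The part of $X$ over $\mathcal B^\circ$ is then a fibre product $X^\circ=X_j\times_{\mathcal B^\circ}X_k$ of two fibre bundles. Their fibres $F_j$ and $F_k$ are punctured spheres.

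The image $K_j$ of $\pi_1(F_j)$ in $\pi_1(X^\circ)$ is the kernel of $\pi_1(X^\circ)\to\pi_1(X_k)$, so it is normal. Likewise the image $K_k$ of $\pi_1(F_k)$ is normal. These two subgroups commute, since they are the images of the factors of $\pi_1(F_j\times F_k)$.

The map $\pi_1(X^\circ)\to\widehat G$ is onto, so $K_j$ and $K_k$ map to commuting normal subgroups. The first contains meridians of $D_S$ and $D'_S$, hence $N_S$. The second contains $N_T$. ∎

For a family $\mathcal F$ of subsets of $[n]$, put $\widehat G_{\mathcal F}=\widehat G/\langle N_S:S\notin\mathcal F\rangle$. For any group, let $vb_1$ be the supremum of the first Betti numbers of its finite-index subgroups. This number is subadditive in extensions and does not increase in quotients.

**Lemma 3.2.** *If $\mathcal F$ is a maximal chain, then $\widehat G_{\mathcal F}$ is solvable and $vb_1(\widehat G_{\mathcal F})\le2n$.*

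*Proof.* First consider
$$
\Lambda=\langle a,b\mid (ab)^2=(ba)^2,\ a^4=b^4=1\rangle .
$$
The element $(ab)^2$ is central, and the quotient by it is the Euclidean triangle group $\mathbb Z^2\rtimes\mathbb Z/4$. Hence $\Lambda$ is solvable. If $\Lambda_0$ is normal of finite index, then $H_1(\Lambda_0,\mathbb Q)^\Lambda\cong H_1(\Lambda,\mathbb Q)=0$. So the powers of $(ab)^2$ lying in $\Lambda_0$ vanish in $H_1(\Lambda_0,\mathbb Q)$. It follows that $vb_1(\Lambda)\le2$.

Let $W_k$ be the space of symmetric forms on $\mathbb C^k\oplus\mathbb Ce$ that are nondegenerate on $\mathbb C^j$ and on $\mathbb C^j\oplus\mathbb Ce$ for all $0\le j\le k$. Denote the corresponding determinants by $\Delta_j,\Delta'_j$. Let $G_k$ be $\pi_1(W_k)$ modulo the fourth powers of the meridians.

The complement of $\bigcup_{S\in\mathcal F}(D_S\cup D'_S)$ in $\Sigma\times Q$ is a fibre bundle over the simply connected variety $\Sigma$, with fibre $W_n$. Therefore $\widehat G_{\mathcal F}$ is a quotient of $G_n$.

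We have $W_0=\mathbb C^*$, so $G_0=\mathbb Z/4$. An extension of a form $q\in W_{k-1}$ to a new basis vector $v$ is specified by three data:

- the orthogonal projection $v_0\in\mathbb C^{k-1}$ of $v$;
- the number $d=q(v-v_0,v-v_0)$;
- the number $s=q(v-v_0,e)$.

With $r=d\,\Delta'_{k-1}/\Delta_{k-1}$, we have
$$
\Delta_k=d\,\Delta_{k-1},\qquad \Delta'_k=(r-s^2)\Delta_{k-1}.
$$
Hence
$$
W_k\cong W_{k-1}\times\mathbb C^{k-1}\times\{(r,s):r(r-s^2)\ne0\}.
$$
The last factor is homotopy equivalent to the complement of the $(2,4)$ torus link. Its fundamental group is $\langle a,b\mid(ab)^2=(ba)^2\rangle$, where $a$ and $b$ are meridians of $\Delta_k$ and $\Delta_k'$. The remaining meridians of $W_k$ project to those of $W_{k-1}$.

Thus $G_k\to G_{k-1}$ is onto, and its kernel is a quotient of $\Lambda$. Induction on $k$ proves both assertions. ∎

**Proposition 3.3.** *The group $\widehat G$ is solvable.*

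*Proof.* We show by induction on $|\mathcal F|$ that every $\widehat G_{\mathcal F}$ is solvable. If $\mathcal F$ is a chain, extend it to a maximal chain and apply Lemma 3.2. Otherwise choose incomparable $S,T\in\mathcal F$. The kernel of
$$
\widehat G_{\mathcal F}\longrightarrow\widehat G_{\mathcal F\setminus\{S\}}\times\widehat G_{\mathcal F\setminus\{T\}}
$$
is the intersection of the images of $N_S$ and $N_T$. It is abelian by Lemma 3.1. ∎

## 4. Construction of the surface

Write a form $q\in Q$ as $(a,\ell,t)$, where
$$a=q|_U,\qquad \ell=q(e,\cdot)|_U,\qquad t=q(e,e).$$
Where $\Delta_S\ne0$, let $c_S$ be the squared norm of $\ell|_{L_S}$ for the form dual to $a|_{L_S}$. Then
$$
y_S:=\Delta'_S/\Delta_S=t-c_S,\qquad \Delta_Sc_S=\operatorname{adj}_S(\ell),
$$
where $\operatorname{adj}_S$ is the quadratic form given by the adjugate of $a|_{L_S}$. The form $\operatorname{adj}_S$ is regular everywhere. If $a|_{L_S}$ has corank one, then $\operatorname{adj}_S(\ell)$ is a nonzero multiple of the square of the value of $\ell$ on the radical.

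We now choose $a$, $\ell$ and $t$ in turn.

### 4.1. The base surface

Let $\mathbf P$ be the projective space of nonzero symmetric forms on $U$, so $\dim\mathbf P\ge2$. Fix a projective embedding of $\Sigma\times\mathbf P$. Let $Y\subset\Sigma\times\mathbf P$ be a smooth surface cut out by general hypersurfaces of a degree $d\ge\dim\mathbf P$.

Let $\mathcal L$ be the pullback of $\mathcal O_{\mathbf P}(1)$ to $Y$, so that $a$ is an $\mathcal L$-valued form on $U\otimes\mathcal O_Y$. Let $Y_S\subset Y$ be the zero scheme of $\Delta_S$, with $Y_\emptyset=\emptyset$.

**Lemma 4.1.**

1. *$\mathcal L$ is ample.*
2. *For $S\ne\emptyset$, $Y_S$ is a smooth irreducible curve. Along it, the radical of $a|_{L_S}$ is a line bundle $R_S$.*
3. *$Y_S\cap Y_T$ is finite for $S\ne T$, and $Y_A\cap Y_B\cap Y_C=\emptyset$ for $A\subsetneq B\subsetneq C$.*
4. *The preimage $X_Y$ of $Y$ under $X\to\Sigma\times\mathbf P$ satisfies $\pi_1(X_Y)\cong\pi_1(X)$.*

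*Proof.* (1) Containing a given positive-dimensional subvariety imposes at least $d+1>\dim\mathbf P$ conditions on a hypersurface of degree $d$. So at each cut, a general hypersurface contains no positive-dimensional component of any fibre over $\mathbf P$. There are at least $\dim\Sigma$ cuts, hence $Y\to\mathbf P$ is finite.

(2) This follows from Bertini's theorem, since symmetric matrices of corank at least two have codimension three.

(3) The first assertion follows from the generality of $Y$. For the second, it suffices to show that the cone of symmetric matrices whose leading principal minors of three given sizes $k_1<k_2<k_3$ vanish has codimension at least three.

Consider the three-dimensional space of matrices with entries $a_{jl}=h_{j+l-1}$, where $h_k=0$ unless $k\in\{k_1,k_2,k_3\}$. If $h_1=\dots=h_{k-1}=0$, the leading minor of size $k$ is $\pm h_k^k$. So this space meets the cone only at the origin, which proves the bound.

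(4) Apply (L). ∎

### 4.2. The linear form

Put $Y_*=\sum_SY_S$, $\mathcal M=\mathcal L^m$ and $\mathcal N=\mathcal L^{2m-1}$. Choose $m$ so large that:

- $\mathcal M$ and $\mathcal N(-Y_*)$ are very ample;
- $H^1(Y,\mathcal N(-Y_*))=0$;
- on each curve $Y_S$, the line bundle $\mathcal K_S=\mathcal L^{m-1}(Y_S-Y_*)|_{Y_S}\otimes R_S$ has $H^1=0$ and $H^0\ne0$.

The group $\mathbb C^*$ acts freely on $X_Y$ by $(a,\ell,t)\mapsto(\lambda a,\lambda^m\ell,\lambda^{2m-1}t)$. The quotient $X'$ is an open subset of the total space of $(U^*\otimes\mathcal M)\oplus\mathcal N$ over $Y\setminus Y_*$. The map $\pi_1(X_Y)\to\pi_1(X')$ is onto.

Choose a general section $\ell\in H^0(Y,U^*\otimes\mathcal M)$, and let $X_\ell\subset X'$ be the threefold lying over its graph. Then
$$\pi_1(X_\ell)\cong\pi_1(X').$$
To see this, apply (L) to the map from $X'$ to the projective space of lines in $U^*\oplus H^0(\mathcal M)^*$, given by the $U^*\otimes\mathcal M$-coordinate and the sections of $\mathcal M$. Its nonempty fibres have dimension one, and $\dim X'=n+3$. A general linear subspace of codimension $n$ is the graph of a general section $\ell$.

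Since $U^*\otimes\mathcal M$ is globally generated, a general $\ell$ also has the following properties. In the last two, $A\lessdot B\lessdot C$.

- **(G1)** The section $\ell|_{R_S}$ of $R_S^*\otimes\mathcal M$ on $Y_S$ has only simple zeros. Its zero set $J_S$ meets no other $Y_T$.
- **(G2)** The rational sections $c_S$ of $\mathcal N$ are pairwise distinct.
- **(G3)** At each point of $Y_B\setminus(Y_A\cup Y_C)$, the form $\ell$ is nonzero on the plane $L_C\cap L_A^\perp$.
- **(G4)** For every $T\ne B$, the regular section
$$h_{AC}=\Delta_A\Delta_C(c_C-c_A)=\Delta_A\operatorname{adj}_C(\ell)-\Delta_C\operatorname{adj}_A(\ell)$$
is nonzero at each point of $Y_B\cap Y_T$.

Property (G1) is Bertini's theorem. Property (G2) holds because the $L_S$ are distinct at a general point of $Y$. Property (G3) holds because a general section of a globally generated rank-two bundle on a curve has no zero.

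For (G4), there are finitely many points to consider. At each, at most one of $\Delta_A,\Delta_C$ vanishes, by Lemma 4.1(3). If one vanishes, the corresponding form has corank one and nonzero adjugate. If neither vanishes, $c_C-c_A$ is the squared norm of $\ell$ on a nondegenerate plane. In both cases $h_{AC}$ is a nonzero quadratic form in the value of $\ell$ at that point.

### 4.3. The interpolation condition

At a point $z\in J_S$, the form $\ell$ descends to the nondegenerate space $L_S/R_S$. Let $\kappa(z)\in\mathcal N_z$ be its squared norm there. If $A\lessdot S$, then $z\notin Y_A$, so $L_A\to L_S/R_S$ is an isometry. Hence $\kappa(z)=c_A(z)$.

Put $J=\bigcup_SJ_S$ and
$$
\mathcal T=\{t\in H^0(Y,\mathcal N): t(z)=\kappa(z)\text{ for all }z\in J\}.
$$
Every $t\in\mathcal T$ satisfies
$$
y_A(z)=0\qquad\text{whenever } z\in J_B\text{ and }A\lessdot B. \tag{2}
$$

**Lemma 4.2.** *The affine space $\mathcal T$ is nonempty. For each $S\neq\emptyset$, some section of $\mathcal N$ vanishes on $J$ but not identically on $Y_S$.*

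*Proof.* Sections of $\mathcal N_S=\mathcal N(Y_S-Y_*)\subset\mathcal N$ vanish on $J_T$ for all $T\ne S$. By the choice of $m$, every section of $\mathcal N_S|_{Y_S}$ extends to $Y$. By (G1),
$$\mathcal N_S|_{Y_S}(-J_S)\cong\mathcal K_S.$$
Since $H^1(\mathcal K_S)=0$, sections of $\mathcal N_S$ take arbitrary prescribed values on $J_S$. Summing over $S$ proves the first assertion. The second follows from $H^0(\mathcal K_S)\neq0$. ∎

Choose a general $t\in\mathcal T$. Now all $\Delta_S$ and $\Delta'_S$ are sections of line bundles on $Y$. Let $Y^\circ$ be the open set where none of them vanishes.

**Lemma 4.3.** *Each of the sections $\Delta_S$ (for $S\neq\emptyset$) and $\Delta'_S$ has a simple zero along some curve on which none of the others vanishes identically. There is a surjection $\pi_1(X)\to\pi_1(Y^\circ)$ taking the meridians of $D_S$ and $D'_S$ to meridians of these curves.*

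*Proof.* Fix $t_0\in\mathcal T$ and a basis $s_1,\dots,s_r$ of the sections of $\mathcal N$ vanishing on $J$. Their span contains $H^0(\mathcal N(-Y_*))$. Therefore
$$
(z,\tau)\longmapsto[\tau-t_0(z):s_1(z):\dots:s_r(z)]
$$
embeds the total space of $\mathcal N$ over $Y\setminus Y_*$ in $\mathbb P^r$. A general hyperplane cuts out the graph of a general $t\in\mathcal T$.

So $Y^\circ$ is a general hyperplane section of the threefold $X_\ell$, and (L) gives $\pi_1(Y^\circ)\cong\pi_1(X_\ell)$. The required surjection is
$$
\pi_1(X)\cong\pi_1(X_Y)\twoheadrightarrow\pi_1(X')\cong\pi_1(X_\ell)\cong\pi_1(Y^\circ).
$$

For $\Delta_S$, take the curve $Y_S$. On it, $\Delta'_S=-\operatorname{adj}_S(\ell)$ is not identically zero, by (G1). For $T\ne S$, neither $\Delta_T$ nor $\Delta'_T=\Delta_T(t-c_T)$ vanishes identically on it, by Lemmas 4.1 and 4.2.

For $\Delta'_S$, note that the locus $\{t=c_S\}$ in $Y\setminus Y_*$ is a general hyperplane section of the graph of $c_S$. It is therefore nonempty and reduced. By (G2), none of its components lies in a locus $\{c_S=c_T\}$ with $T\ne S$. Take any component.

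Finally, take a small disc transversal to one of these curves at a general point. After trivializing $\mathcal L$, it lifts to a disc in $\Sigma\times Q$ which is transversal to the corresponding divisor and misses the others. The punctured disc lifts into $X_Y$. This proves the assertion about meridians. ∎

### 4.4. The cover

On $Y^\circ$ the section $t=y_\emptyset$ has no zero. So $\langle\ ,\ \rangle=t\cdot a$ is a nondegenerate $\mathcal O$-valued form on each $L_S\otimes\mathcal M^{-1}$. On this bundle $\ell$ is a linear form of squared norm $c_S/t$.

Consider the finite étale cover of $Y^\circ$ which parametrizes, for every $S\ne\emptyset$,

- a number $w_S$ with $w_S^4=y_S/t$, and
- an *orientation* $o_S$, meaning a vector of squared norm one in $\det(L_S\otimes\mathcal M^{-1})$.

Put $w_\emptyset=o_\emptyset=1$. Let $Z^\circ$ be a connected component of this cover. It is Galois over $Y^\circ$, and its group $\Phi$ is abelian of exponent dividing four.

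Let $\pi:Z\to Y$ be the minimal resolution of the normalization of $Y$ in $Z^\circ$. Then $Z$ is a smooth projective surface containing $Z^\circ$, and $\Phi$ acts on it. Hence the kernel of $\pi_1(Z^\circ)\to\pi_1(Z)$ is normal in $\pi_1(Y^\circ)$. Let $G$ be the quotient of $\pi_1(Y^\circ)$ by this kernel, so that
$$
1\to\pi_1(Z)\to G\to\Phi\to1 .
$$

**Proposition 4.4.** *The group $G$ is a quotient of $\widehat G$, and $\pi_1(Z)$ is virtually nilpotent.*

*Proof.* Let $s\mapsto\gamma(s)$ be a disc defining a meridian in $Y^\circ$. On the punctured disc, the map $s\mapsto\gamma(s^4)$ lifts to $Z^\circ$, and the lift extends to a map from the whole disc to $Z$. So the fourth power of the meridian is trivial in $G$. Lemma 4.3 now gives a surjection $\widehat G\to G$. Apply Proposition 3.3 and (D). ∎

## 5. A cup-product relation for each square

For $A\lessdot B$, let $b_{AB}$ be the section of $(L_B\cap L_A^\perp)\otimes\mathcal M^{-1}$ over $Z^\circ$ defined by $o_A\wedge b_{AB}=o_B$. It is a unit vector. The function $u_{AB}=\ell(b_{AB})$ satisfies
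$$
u_{AB}^2=(c_B-c_A)/t=w_A^4-w_B^4 .
$$
Let $E$ be the smooth projective curve of genus one with affine equation $v^2=x^4-1$, and let $\omega=dx/v$. The map
$$
f_{AB}=\left(\frac{w_A}{w_B},\frac{u_{AB}}{w_B^2}\right):Z^\circ\to E
$$
extends to $Z$, as does any rational map from a smooth variety to an abelian variety. Put $\omega_{AB}=f_{AB}^*\omega$.

**Proposition 5.1.** *If $A\lessdot B_1\lessdot C$ and $A\lessdot B_2\lessdot C$, then*
$$
[\omega_{AB_1}\wedge\overline\omega_{B_1C}]=[\omega_{AB_2}\wedge\overline\omega_{B_2C}]\quad\text{in }H^2(Z,\mathbb C).
$$

We will represent both sides by divisors with complex coefficients and show that the two divisors are equal. We may assume $B_1\ne B_2$.

For $\zeta^4=1$ and $\varepsilon=\pm1$, let $\mathcal G_{\zeta,\varepsilon}\subset E\times E$ be the graph of the automorphism $(x,v)\mapsto(\zeta x,\varepsilon v)$. This automorphism multiplies $\omega$ by $\lambda=\zeta\varepsilon$. If $\omega_1,\omega_2$ are the two pullbacks of $\omega$, the graph has class
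$$c\,(\omega_2-\lambda\omega_1)\wedge\overline{(\omega_2-\lambda\omega_1)},$$
where $c\ne0$ depends only on $(E,\omega)$. Hence the divisor
$$
\Theta=\sum_{\zeta,\varepsilon}(\zeta\varepsilon)^{-1}\mathcal G_{\zeta,\varepsilon}
$$
has class $-8c\,\omega_1\wedge\overline\omega_2$.

For $B\in\{B_1,B_2\}$, write $u=u_{AB}$ and $u'=u_{BC}$, and define
$$
\varphi_B=\left(\Big(\frac{w_A}{w_B},\frac{u}{w_B^2}\Big),\Big(\frac{w_C}{w_B},\frac{iu'}{w_B^2}\Big)\right):Z\to E\times E .
$$
The first component is $f_{AB}$. The second is $f_{BC}$ followed by $(x,v)\mapsto(1/x,iv/x^2)$, which multiplies $\omega$ by $i$.

By (G2) we have $y_A\ne y_C$, so $\varphi_B(Z)$ lies in none of the graphs. Thus $\varphi_B^*\Theta$ is a divisor of class $8ic\,[\omega_{AB}\wedge\overline\omega_{BC}]$. It suffices to prove
$$\varphi_{B_1}^*\Theta=\varphi_{B_2}^*\Theta. \tag{3}$$

Fix a prime divisor $H\subset Z$, and let $\nu$ be the order of vanishing along it. Put
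$$
p_\pm=u\pm iu',\qquad \delta_B=\nu(p_-/p_+),\qquad K=\nu(1-y_C/y_A).
$$
If $K>0$, then $w_C/w_A$ is constant on $H$, equal to a fourth root of unity $\zeta_0$. In that case write
$$\operatorname{clip}_K(\delta)=\max(-K,\min(K,\delta)).$$
Neither $K$ nor $\zeta_0$ depends on $B$.

**Lemma 5.2.** *The coefficient of $H$ in $\varphi_B^*\Theta$ is $0$ if $K\le0$, and is $\zeta_0^{-1}\operatorname{clip}_K(\delta_B)$ if $K>0$.*

*Proof.* Divide $w_A,w_B,w_C$ by $w_A$, and divide $u,u'$ by $w_A^2$. This changes none of the quantities in the statement, so we may assume $w_A=1$. Put $w=w_B$ and $r=w_C$. The coordinates of $\varphi_B$ are
$$
(x_1,v_1)=(1/w,\,u/w^2),\qquad(x_2,v_2)=(r/w,\,iu'/w^2).
$$
We have $u^2=1-w^4$ and $p_+p_-=1-r^4$, so $\nu(p_+)+\nu(p_-)=K$.

If $K\le0$, the four numbers $\nu(r-\zeta)$ are equal. If $K>0$, then $\nu(r-\zeta_0)=K$ and the other three are zero.

*Case 1: $\nu(w)=0$.* If $\nu(r)<0$, then $K<0$ and $\varphi_B(H)$ lies in no graph. Otherwise all four coordinates are regular along $H$. The ideal of $\mathcal G_{\zeta,\varepsilon}$ is $(x_2-\zeta x_1,\,v_2-\varepsilon v_1)$, so its pullback has multiplicity
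$$
\min\big(\nu(r-\zeta),\ \nu(iu'-\varepsilon u)\big).
$$
This is zero if $K\le0$. If $K>0$, only $\zeta=\zeta_0$ contributes. Since $0\le\nu(p_\pm)\le K$, the coefficient is $\zeta_0^{-1}(\nu(p_-)-\nu(p_+))=\zeta_0^{-1}\delta_B$, and $|\delta_B|\le K$.

*Case 2: $\nu(w)\ne0$.* Then $x_1$ is identically $0$ or identically $\infty$ on $H$. If $x_2$ does not have the same constant value, then $K\le0$ and $\varphi_B(H)$ lies in no graph.

Otherwise $\varphi_B(H)$ is a point lying on exactly four graphs $\mathcal G_{\zeta,\varepsilon(\zeta)}$, one for each $\zeta$. Over $x=0$ the sign $\varepsilon(\zeta)$ is constant, and over $x=\infty$ it is a constant times $\zeta^2$. In both cases $\sum_\zeta(\zeta\varepsilon(\zeta))^{-1}=0$.

Use $x$ or $1/x$ as a local coordinate on $E$. The multiplicity of the pullback of $\mathcal G_{\zeta,\varepsilon(\zeta)}$ is then $\nu(r-\zeta)$ plus a number independent of $\zeta$. So the coefficient is $0$ if $K\le0$, and is $\zeta_0^{-1}\varepsilon(\zeta_0)K$ if $K>0$.

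Suppose $K>0$. The sign $\varepsilon(\zeta_0)$ is the value of $v_2/v_1=iu'/u$ on $H$. Also $\nu(u)\le0$, because $u^2=1-w^4$. If $\varepsilon(\zeta_0)=1$, then $\nu(p_+)=\nu(u)\le0$, so $\delta_B=K-2\nu(p_+)\ge K$. If $\varepsilon(\zeta_0)=-1$, the same argument gives $\delta_B\le-K$. Hence $\varepsilon(\zeta_0)K=\operatorname{clip}_K(\delta_B)$. ∎

**Lemma 5.3.** *If $K>0$, then $\operatorname{clip}_K(\delta_{B_1})=\operatorname{clip}_K(\delta_{B_2})$.*

*Proof.* Write $\delta_j=\delta_{B_j}$. Let $z\in Y$ be the image of a general point of $H$, and trivialize all line bundles near $z$. A function holomorphic near $z$ has $\nu\ge0$, with equality if it is nonzero at $z$.

Over $Z^\circ$, the pairs $(b_j,b_j')=(b_{AB_j},b_{B_jC})$ are orthonormal bases of the plane $\Pi=L_C\cap L_A^\perp$. They have the same orientation, since $o_A\wedge b_j\wedge b'_j=o_C$. Therefore
$$
b_2\pm ib_2'=\gamma^{\pm1}(b_1\pm ib_1')
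$$
for some rational function $\gamma$ on $Z$. Let $I_\pm\subset\Pi$ be the isotropic lines spanned by these vectors. If $\Pi\cap L_{B_j}$ is spanned by $n_++n_-$ with $n_\pm\in I_\pm$, then
$$
\delta_j=\nu\big(\ell(n_-)/\ell(n_+)\big). \tag{4}
$$

*Case 1: $z\notin Y_{B_1}\cup Y_{B_2}$.* We have
$$
\Big(\frac{\gamma+\gamma^{-1}}2\Big)^2=\langle b_1,b_2\rangle^2=\langle o_{B_1},o_{B_2}\rangle^2=\frac{\mu^2}{\Delta_{B_1}\Delta_{B_2}},
$$
where $\mu$ is the determinant of the pairing $a$ between local frames of $L_{B_1}$ and $L_{B_2}$. The right side is regular at $z$. Hence $\nu(\gamma)=0$ and $\delta_1=\delta_2$.

*Case 2: $z\in Y_{B_1}$.* The case $z\in Y_{B_2}$ is symmetric. Since
$$1-y_C/y_A=h_{AC}/(\Delta'_A\Delta_C)$$
and $K>0$, we have $h_{AC}(z)=0$. By (G4), the point $z$ lies on none of $Y_A$, $Y_C$, $Y_{B_2}$.

Near $z$, therefore, $y_A$ is holomorphic, $\Pi$ is a nondegenerate plane bundle, and $I_\pm$ come from its two isotropic line subbundles. The line $\Pi\cap L_{B_2}$ is not isotropic at $z$, whereas $\Pi\cap L_{B_1}$ is. Exchanging $I_+$ and $I_-$ changes the sign of both $\delta_j$, so we may assume that $\Pi\cap L_{B_1}=I_+$ at $z$.

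Choose local generators $n_\pm$ of $I_\pm$ such that $n_++n_-$ spans $\Pi\cap L_{B_2}$. Then $\Pi\cap L_{B_1}$ is spanned by $n_++\alpha n_-$ for a holomorphic function $\alpha$. The squared norm of this vector is $\alpha$ times a unit, so $\alpha$ is a local equation of $Y_{B_1}$.

Put $\beta_\pm=\ell(n_\pm)$. Then $c_C-c_A$ is $\beta_+\beta_-$ times a unit. Together with (4), this gives
$$
\delta_2=\nu(\beta_-)-\nu(\beta_+),\qquad
\delta_1=\delta_2+\nu(\alpha),\qquad
K=\nu(\beta_+)+\nu(\beta_-)-\nu(y_A).
$$

If $\beta_+(z)\ne0$, then $\delta_1\ge\delta_2=\nu(\beta_-)\ge K$. Both clipped values equal $K$.

Suppose that $\beta_+(z)=0$. Along $Y_{B_1}$ the vector $n_+$ spans the radical $R_{B_1}$, so $z\in J_{B_1}$. By (G1), the functions $\alpha,\beta_+$ are local coordinates at $z$. By (G3), $\beta_-(z)\ne0$.

The interpolation condition (2) gives $y_A(z)=0$, so $y_A$ lies in the ideal $(\alpha,\beta_+)$. Thus
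$$\nu(y_A)\ge\min(\nu(\alpha),\nu(\beta_+)).$$
Since $K=\nu(\beta_+)-\nu(y_A)>0$, it follows that $\nu(y_A)\ge\nu(\alpha)$. Therefore
$$
\delta_2\le\delta_1=\nu(\alpha)-\nu(\beta_+)\le-K,
$$
and both clipped values equal $-K$. ∎

Lemmas 5.2 and 5.3 prove (3), and hence Proposition 5.1.

## 6. The Lie algebra

By Proposition 4.4, there is a torsion-free nilpotent subgroup $\Gamma\subset\pi_1(Z)$ which is normal and of finite index in $G$. Let $Z_n\to Z$ be the corresponding étale cover. This is the surface of Theorem A.

From now on $N_S$ denotes the image in $G$ of the subgroup defined in §3. We put $G_{\mathcal F}=G/\langle N_S:S\notin\mathcal F\rangle$.

### 6.1. The first cohomology

An *edge* is an unordered pair $\{A,B\}$ with $A\lessdot B$. An *arrow* $(S,T)$ is an edge with either of its two directions. There are $n2^n$ arrows. A path of arrows is *monotone* if its sets increase throughout or decrease throughout.

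If $B=A\cup\{k\}$, put $\epsilon_{AB}=(-1)^{\#\{j\in A:\,j<k\}}$. The product of these signs around each square of the cube is $-1$. For an arrow $(S,T)$ on the edge $A\lessdot B$, define
$$
\theta_{ST}=\begin{cases}\epsilon_{AB}[\omega_{AB}]&\text{if }|S|\text{ is even},\\ \epsilon_{AB}[\overline\omega_{AB}]&\text{if }|S|\text{ is odd}.\end{cases}
$$
Thus $\theta_{TS}=\overline\theta_{ST}$. Let $S,T,V$ and $S,T',V$ be the two monotone paths of length two with the same ends. Proposition 5.1 and its complex conjugate give
$$
\theta_{ST}\theta_{TV}+\theta_{ST'}\theta_{T'V}=0. \tag{5}
$$

By Lemma 4.3, for $V\neq\emptyset$ the image of $N_V$ in $\Phi$ contains the element $\tau_V$ which multiplies $w_V$ by $i$ and fixes all other roots and all orientations. It comes from a meridian of $D'_V$. From the formula for $f_{AB}$,
$$\tau_V^*\omega_{AB}=i\,\omega_{AB}\qquad\text{if }V\in\{A,B\}.$$
If $V\notin\{\emptyset,A,B\}$, then all of $N_V$ fixes $f_{AB}$, because $w_A,w_B,o_A,o_B$ are unramified along the corresponding curves of Lemma 4.3. The map $f_{AB}$ is nonconstant, since $\tau_B$ does not fix $w_A/w_B$. So each $\theta_{ST}$ is nonzero.

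Assign to the arrow $(S,T)$ the *weight* $[S]-[T]$ in the free abelian group on the subsets of $[n]$. On a product of classes $\theta$ of total weight $\xi$, the element $\tau_V$ acts by $i^{(-1)^{|V|}\xi_V}$. The coordinates of $\xi$ sum to zero, so these eigenvalues determine $\xi$ modulo $4$.

For one arrow, or for two distinct arrows, they determine $\xi$ itself. Indeed, the coordinates lie in $[-2,2]$, so an ambiguity would require both a coordinate $2$ and a coordinate $-2$. This forces the two arrows to coincide. In particular, the $\theta_{ST}$ are linearly independent.

**Lemma 6.1.** *The classes $\theta_{ST}$ form a basis of $H^1(Z_n,\mathbb C)=H^1(\Gamma,\mathbb C)$.*

*Proof.* For an irreducible complex representation $\mathbb V$ of $G/\Gamma$, we have
$$H^1(G,\mathbb V)=(H^1(\Gamma,\mathbb C)\otimes\mathbb V)^G.$$
So $H^1(\Gamma,\mathbb C)$ is spanned by the coordinates of the restrictions of cocycles $G\to\mathbb V$, as $\mathbb V$ varies.

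Let $\mathcal F(\mathbb V)$ be the family of those $S$ for which $N_S$ acts nontrivially on $\mathbb V$. For any other $S$, a cocycle restricts to a homomorphism $N_S\to\mathbb V$. This homomorphism is zero, because $N_S$ is generated by torsion elements. Hence every cocycle factors through $G_{\mathcal F(\mathbb V)}$.

If $S\in\mathcal F(\mathbb V)$, then $\mathbb V^{N_S}=0$ by irreducibility, so $H^1(G,\mathbb V)$ injects into $H^1(N_S,\mathbb V)^G$. Suppose that $T\in\mathcal F(\mathbb V)$ is incomparable with $S$. Then $N_T$ centralizes $N_S$ and acts on $\mathbb V$ through a finite group. Therefore
$$H^1(N_S,\mathbb V)^{N_T}=H^1(N_S,\mathbb V^{N_T})=0.$$
So $H^1(G,\mathbb V)=0$ unless $\mathcal F(\mathbb V)$ is a chain.

It follows that $H^1(\Gamma,\mathbb C)$ is the sum of the subspaces $H^1(\Gamma_{\mathcal F},\mathbb C)$, where $\mathcal F$ is a maximal chain and $\Gamma_{\mathcal F}$ is the image of $\Gamma$ in $G_{\mathcal F}$. Each has dimension at most $2n$, by Lemma 3.2.

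For an arrow $(S,T)$ in $\mathcal F$, the class $\theta_{ST}$ is an eigenvector of $G$ fixed by every $N_V$ with $V\notin\mathcal F$. By the first two paragraphs, it lies in $H^1(\Gamma_{\mathcal F},\mathbb C)$. These $2n$ independent classes therefore span that subspace. ∎

Thus $b_1(Z_n)=n2^n$ and $H^1(Z_n,\mathbb Q)=H^1(Z,\mathbb Q)$. Since $H^2(Z,\mathbb Q)$ injects into $H^2(Z_n,\mathbb Q)$, we get $\mathfrak h(Z_n)=\mathfrak h(Z)$. By (F),
$$\mathfrak h:=\mathfrak h(Z)\otimes\mathbb C\cong\operatorname{gr}\Gamma\otimes\mathbb C.$$
This Lie algebra is finite-dimensional, and it has the same class as the torsion-free group $\Gamma$. It is generated by the basis $x_{ST}$ dual to $\theta_{ST}$, subject to (1).

### 6.2. The class is at most $n$

Let $\mathfrak n_V\subset\mathfrak h$ be the ideal generated by the $x_{ST}$ with $V\in\{S,T\}$. Call two arrows *composable* if the target of one is the source of the other. Put $z_{ST}=[x_{ST},x_{TS}]$.

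**Lemma 6.2.**

1. *If $V$ and $V'$ are incomparable, then $[\mathfrak n_V,\mathfrak n_{V'}]=0$.*
2. *The generators of two non-composable arrows commute.*
3. *For the two paths in (5), we have $[x_{ST},x_{TV}]=[x_{ST'},x_{T'V}]$.*
4. *Each $z_{ST}$ is a linear combination of the elements $z$ belonging to other edges.*

*Proof.* (1) The normal subgroup $N_V\cap\Gamma$, with the filtration induced from $\Gamma$, defines a graded ideal of $\operatorname{gr}\Gamma\otimes\mathbb C$. Since $[N_V,\Gamma]\subset N_V\cap\Gamma$, this ideal contains $(\tau_V-1)H_1(\Gamma,\mathbb C)$, and hence $\mathfrak n_V$. Apply Lemma 3.1.

For the remaining parts, note that the product of any two distinct classes $\theta$ is nonzero. Otherwise, by relation (1), $\mathfrak h$ would map onto the free Lie algebra on two generators, contradicting finite-dimensionality. Note also that relation (1) splits into one relation for each weight, by the eigenspace decomposition of $H^2(Z,\mathbb C)$.

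(2) Let $(S,T)$ and $(S',T')$ be distinct and not composable. The only other pair that can have the same weight is $(S,T'),(S',T)$. If this is a different pair of arrows, then $S,T,S',T'$ are the vertices of a square. In that case either $S,S'$ or $T,T'$ are incomparable, and part (1) applies. Otherwise the relation of this weight has a single term, so the bracket vanishes.

(3) The relation of weight $[S]-[V]$ has exactly two terms. Apply (5).

(4) The relation of weight zero is $\sum_{\text{edges}}\theta_{ST}\theta_{TS}\otimes z_{ST}=0$, and all its coefficients are nonzero. ∎

For distinct comparable sets $S,V$, let $x_{SV}$ be the iterated bracket of the generators along a monotone path from $S$ to $V$. By Lemma 6.2(2) and the Jacobi identity, it does not depend on the placement of the brackets. By Lemma 6.2(3), it does not depend on the path. It follows that $x_{SV}\in\mathfrak n_T$ for every $T$ between $S$ and $V$, endpoints included.

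**Lemma 6.3.** *The elements $z_{ST}$ are central. Together with the elements $x_{SV}$, they span $\mathfrak h$.*

*Proof.* We compute brackets with the generators.

The bracket of two generators is zero unless their arrows are composable. If the arrows are opposite, it is an element $z$. If they form a monotone path, it is an element $\pm x_{SV}$. Otherwise the two ends of the path are incomparable, and the bracket is zero.

Next let $x_{SV}$ have degree at least two, and consider a generator $x_{TT'}$.

- If $T$ or $T'$ lies strictly between $S$ and $V$, it is incomparable with another set between them. The bracket is then zero by Lemma 6.2(1).
- If $T$ or $T'$ is incomparable with $S$ or $V$, the bracket is zero for the same reason.
- In the remaining cases, either $(T,T')$ extends the path from $S$ to $V$ monotonically, or it is composable with no arrow of that path. The bracket is accordingly $\pm$ the element of the longer path, or zero.

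Finally let $\sigma$ be an arrow on an edge other than $\{S,T\}$. It is composable with at most one of $(S,T)$ and $(T,S)$; say it is not composable with $(T,S)$. Then
$$[z_{ST},x_\sigma]=\pm[x_{TS},[x_{ST},x_\sigma]].$$
The inner bracket is zero, or belongs to a monotone path of length two with middle set $S$ or $T$. By the first case above, the outer bracket vanishes.

So $z_{ST}$ commutes with the generators of all other edges. By Lemma 6.2(4), it also commutes with $x_{ST}$ and $x_{TS}$. Thus it is central, and the stated span is stable under bracketing with every generator. ∎

The element $x_{SV}$ has degree $\big||S|-|V|\big|\le n$, and $z_{ST}$ has degree $2\le n$. Hence $\Gamma$ has class at most $n$.

### 6.3. Proof of Theorem A

Let $\mathsf E_{AB}$ be the matrix units with rows and columns indexed by the subsets of $[n]$. For $A\lessdot B$, put
$$
\rho(x_{AB})=\mathsf E_{AB},\qquad\rho(x_{BA})=0 .
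$$
Under this substitution the left side of (1) becomes
$$
\sum_{A\lessdot B\lessdot C}\theta_{AB}\theta_{BC}\otimes\mathsf E_{AC},
$$
which is zero by (5). So $\rho$ is a representation of $\mathfrak h$. It sends the element $x_{\emptyset,[n]}$ of degree $n$ to $\mathsf E_{\emptyset,[n]}\ne0$. Therefore $\Gamma=\pi_1(Z_n)$ has class exactly $n$.

It remains to embed $\mathrm{UT}_{n+1}(\mathbb Z)$. By Lemma 6.1,
$$H^1(Z,\mathbb Q)=\bigoplus_{A\lessdot B}f_{AB}^*H^1(E,\mathbb Q).$$
So the plane spanned by the conjugate vectors $x_{AB}$ and $x_{BA}$ is defined over $\mathbb Q$. Put $S_k=\{1,\dots,k\}$, and for $1\le k\le n$ choose a nonzero rational vector
$$
\eta_k=\lambda_kx_{S_{k-1}S_k}+\overline\lambda_kx_{S_kS_{k-1}}\in\mathfrak h(Z).
$$

By Lemma 6.2(2), $[\eta_j,\eta_k]=0$ for $|j-k|\ge2$. The bracket $[\eta_k,\eta_{k+1}]$ is a combination of $x_{S_{k-1}S_{k+1}}$ and $x_{S_{k+1}S_{k-1}}$. By the proof of Lemma 6.3, it commutes with $\eta_k$ and $\eta_{k+1}$.

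These are the Serre relations defining the Lie algebra of $\mathrm{UT}_{n+1}(\mathbb Q)$. We obtain a homomorphism from that Lie algebra to $\mathfrak h(Z)$. It is injective, because $\rho(\eta_k)=\lambda_k\mathsf E_{S_{k-1}S_k}$ with $\lambda_k\neq0$.

By (F), $\mathfrak h(Z)$ is the Lie algebra of the rational Malcev completion $\Gamma_{\mathbb Q}\supset\Gamma$. So $\mathrm{UT}_{n+1}(\mathbb Q)$ embeds in $\Gamma_{\mathbb Q}$.

Every element of $\Gamma_{\mathbb Q}$ has a positive power in $\Gamma$. Choose $r\ge1$ such that the $r$-th powers of the $n$ standard generators of $\mathrm{UT}_{n+1}(\mathbb Z)$ lie in $\Gamma$. These powers generate a conjugate of $\mathrm{UT}_{n+1}(\mathbb Z)$ by a rational diagonal matrix. This proves Theorem A. ∎

### 6.4. Proof of Corollary B

Let $N$ be finitely generated and nilpotent. It is residually finite and its torsion subgroup is finite. Hence it embeds in $(N/\mathrm{torsion})\times F$ for some finite quotient $F$ of $N$.

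The first factor embeds in $\mathrm{UT}_{n+1}(\mathbb Z)$ for some $n\geq2$ [Seg, Chapter 5], and so in $\pi_1(Z_n)$. By Serre [Ser, Proposition 15], $F$ is the fundamental group of a smooth projective variety $M$. By (L), a general surface section of $Z_n\times M$ has fundamental group $\pi_1(Z_n)\times F$. This group is nilpotent and contains $N$. ∎
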